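\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title{Pair correlations and Poisson statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Bloom and Walker showed that a logarithmic saving in additive energy forces almost every dilate of an integer sequence to have poissonian pair correlations. We show that, if the terms are also spread over enough $p$-adic valuations, then the whole local point process is Poisson, so that the gaps are exponentially distributed. No correlation beyond the second is estimated. As an application we prove the analogue of the metric Rudnick--Sarnak gap conjecture for Mazur's $k$-powered numbers, a set with $x^{1/k+o(1)}$ elements up to $x$ which contains the $k$th powers. We also show that a small product set forces Poisson statistics in measure.
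\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal{A}$ be an increasing sequence of natural numbers, and write $A_N$ for the set of its first $N$ terms. The sequence is called \emph{metric poissonian} if, for almost all $\alpha$ and every $s>0$,
\[\frac1N\big\lvert\{(a,b)\in A_N^2: a\neq b,\ \Vert\alpha(a-b)\Vert\leqslant s/N\}\big\rvert\longrightarrow 2s .\]
Following Aistleitner, Larcher, and Lewko \cite{ALL}, this property has been studied through the additive energy $E(A)$, the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. Our starting point is the following result.

\begin{Theorem}[Bloom and Walker \cite{BW}]\label{thm:BW}
There is an absolute constant $C$ such that every sequence with $E(A_N)\ll N^3/(\log N)^C$ is metric poissonian.
\end{Theorem}
\noindent An explicit value of $C$ is given in \cite{BM}, but any value will serve for us.

Pair correlations are a first test of a much stronger prediction, that on the scale $1/N$ the points of $\alpha A_N$ modulo $1$ look like independent random points. For a set $A$ of $N$ natural numbers, let $\xi(A,\alpha)$ be the random multiset
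\[\{N(a\alpha-x+m): a\in A,\ m\in\mathbb{Z}\}\subset\mathbb{R},\]
where $\alpha$ is fixed and $x$ is uniformly distributed on $[0,1]$.

\begin{Definition}
We call $\mathcal{A}$ \emph{fully metric poissonian} if, for almost all $\alpha$, the point process $\xi(A_N,\alpha)$ converges in distribution to the Poisson process of intensity $1$.
\end{Definition}

This includes the exponential law for the gaps. Indeed, if $\gamma_1/N,\dots,\gamma_N/N$ are the gaps between neighbouring points of $\alpha A_N$ on the circle, then $\xi(A_N,\alpha)$ misses $[0,s]$ with probability $N^{-1}\sum_i\max(\gamma_i-s,0)$. These are convex functions of $s$, so their convergence to $e^{-s}$ may be differentiated, giving
\begin{equation}\label{eq:gaps}
\frac1N\lvert\{i:\gamma_i>s\}\rvert\longrightarrow e^{-s}\qquad (s>0).
\end{equation}

Since the work of Rudnick and Sarnak \cite{RS} it has been expected that the $k$th powers are fully metric poissonian for each $k\geqslant2$. The usual approach is to compute the correlations of every order. Rudnick and Zaharescu \cite{RZ} did this for lacunary sequences. For $k$th powers, Lutsko, Rome, and Technau \cite{LRT} recently obtained the $\ell$-point correlation when $k>(2\ell)^{4\ell}$. For a fixed $k$ this covers finitely many orders, and gives only an approximation to (\ref{eq:gaps}). Hauke \cite{Hau} obtained all orders for certain rough numbers and badly approximable $\alpha$, but that result fails for almost all $\alpha$. We know of no explicit sequence of polynomial growth in the literature which has been shown to be fully metric poissonian.

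Our main result is that, under one multiplicative hypothesis, the pair correlation already implies the full Poisson law. For a finite set $A\subset\mathbb{N}$ put
\[\delta(A):=\min_{p\text{ prime}}\ \max_{j\geqslant0}\ \frac{\lvert\{a\in A: v_p(a)=j\}\rvert}{\lvert A\rvert},\]
where $v_p$ is the $p$-adic valuation.

\begin{Theorem}\label{thm:main}
Suppose that $\delta(A_N)=o((\log\log N)^{-2})$. If $\mathcal{A}$ is metric poissonian, and in particular if $E(A_N)\ll N^3/(\log N)^C$ with $C$ as in Theorem \ref{thm:BW}, then $\mathcal{A}$ is fully metric poissonian.
\end{Theorem}

The $k$th powers do not satisfy this hypothesis, and we do not prove the conjecture for them. We can prove it for the smoothed version of the powers that Mazur \cite{Maz} introduced in connection with the $abc$ conjecture. For real $k>1$, the \emph{$k$-powered numbers} are
\[\mathcal{M}_k:=\{m\in\mathbb{N}:\rad(m)^k\leqslant m\},\qquad \rad(m):=\prod_{p\mid m}p .\]
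When $k$ is an integer this set contains every $k$th power. Its counting function $M(x)$ is $x^{1/k+o(1)}$, and an asymptotic formula is given in \cite{BR}. In section \ref{sec:powered} we show that its valuations are widely spread.

\begin{Theorem}\label{thm:powered}
Let $k>1$ and let $p_1,\dots,p_r$ be distinct primes. Uniformly for $x\geqslant2$ and $j_1,\dots,j_r\geqslant0$,
\[\lvert\{m\in\mathcal{M}_k: m\leqslant x,\ v_{p_s}(m)=j_s\text{ for all }s\}\rvert\ll_{k,p_1,\dots,p_r}M(x)(\log x)^{-r/4}.\]
\end{Theorem}

\begin{Corollary}\label{cor:powered}
For every real $k>1$ the $k$-powered numbers are fully metric poissonian. More generally, so is $\{m^d:m\in\mathcal{B}\}$ for every $d\in\mathbb{N}$ and every $\mathcal{B}\subset\mathcal{M}_k$ with $\lvert\mathcal{B}\cap[1,x]\rvert\gg M(x)(\log x)^{-1/5}$ for all large $x$.
\end{Corollary}
\begin{proof}
Let $x$ be the $N$th element of $\mathcal{B}$, so that $x\geqslant N$ and $M(x)\ll N(\log x)^{1/5}$. The case $r=1$ of Theorem \ref{thm:powered} gives $\delta(A_N)\ll(\log N)^{-1/20}$.

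If $a_1+a_2=a_3+a_4$ then, at each prime, the least of the four valuations is attained at least twice. Hence one of the six pairs of variables has equal valuations at $r$ of the first $6r$ primes. By Theorem \ref{thm:powered} there are $O_r(N^2(\log x)^{1/5-r/4})$ choices for this pair, and then at most $N$ for the other two variables. For large $r$ this verifies the energy hypothesis of Theorem \ref{thm:main}.
\end{proof}

Thus the squares lie inside a fully metric poissonian sequence with counting function $x^{1/2+o(1)}$. For every $\varepsilon>0$ they also contain an explicit one with counting function $\gg x^{1/2-\varepsilon}$.

For convergence in measure, neither a rate nor an energy hypothesis is required. By a \emph{test function} we mean a compactly supported $C^1$ function $g:\mathbb{R}\to[0,1]$. We write
\[G(g,A,\alpha):=\E\prod_{y\in\xi(A,\alpha)}(1-g(y)).\]
Since $\xi(A,\alpha)$ has intensity $1$, replacing $g$ by $\tilde g$ changes $G$ by at most $\Vert g-\tilde g\Vert_1$. By the standard criterion in terms of Laplace functionals \cite[Chapter 4]{Kal}, convergence to the Poisson process is therefore equivalent to $G\to\exp(-\int g)$ for each $g$ in a countable $L^1$-dense set of test functions.

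\begin{Theorem}\label{thm:finite}
Let $A\subset\mathbb{N}$ be a finite non-empty set, let $\delta=\delta(A)$, and let $g$ be a test function. Then
\[\int_0^1\Big\lvert G(g,A,\alpha)-\exp\Big(-\int g\Big)\Big\rvert\,d\alpha\ll_g\big(\delta\log(2/\delta)\big)^{1/2}.\]
\end{Theorem}

The quantity $\delta(A)$ is small whenever the product set $AA$ is small. This is proved in section \ref{sec:sp}.

\begin{Theorem}\label{thm:sp}
If $A\subset\mathbb{N}$ is finite, $\lvert A\rvert\geqslant2$, and $\lvert AA\rvert\leqslant\lvert A\rvert^{1+\varepsilon}$, then $\delta(A)\ll\varepsilon^{1/2}$.
\end{Theorem}

\begin{Corollary}
For each $N$ let $A_N$ be a set of $N$ natural numbers. Suppose either that $\lvert A_NA_N\rvert=N^{1+o(1)}$, or that $A_N=\{n\varphi(n):n\leqslant N\}$. Then $G(g,A_N,\alpha)\to\exp(-\int g)$ in measure for every test function $g$, and so (\ref{eq:gaps}) holds in measure.
\end{Corollary}
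\begin{proof}
By Theorem \ref{thm:finite} it suffices that $\delta(A_N)\to0$. In the first case this is Theorem \ref{thm:sp}. In the second, the numbers $n\varphi(n)$ are distinct, since the largest prime factor of $n$ and its exponent can be read off from $n\varphi(n)$ and one may then induct. Hal\'asz \cite{Hal} proved that a real additive function $f$ takes any given value at $\ll N(\sum_{p\leqslant N,\,f(p)\neq0}1/p)^{-1/2}$ integers $n\leqslant N$. With $f(n)=v_2(n\varphi(n))$ this gives $\delta(A_N)\ll(\log\log N)^{-1/2}$.
\end{proof}

\textbf{Notation}: We write $e(y)=e^{2\pi iy}$ and $\hat g(y)=\int g(u)e(-uy)\,du$. The functions $\omega(n)$ and $\Omega(n)$ count the prime factors of $n$ without and with multiplicity. The symbols $O$, $\ll$, and $\asymp$ have their usual meanings, and $c$ is a positive constant which may change from line to line. Integrals in $\alpha$ and $x$ are over $\mathbb{R}/\mathbb{Z}$.

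\section{Proofs}
Adding a multiple of $p^{-j}$ to $\alpha$ leaves $a\alpha$ fixed when $v_p(a)\geqslant j$, but scatters it when $v_p(a)$ is much smaller than $j$. This lets us remove the points a few at a time, in order of valuation. At each step the points that remain enter only through a bounded function, so their correlations are never needed.

The argument is modelled on the martingale method for lacunary series \cite{PS} and on Freedman's Poisson approximation for dependent events \cite{Fre}. Splitting by valuation is familiar in sum-product theory from the work of Chang \cite{Cha}.

Fix a non-zero test function $g$, on which all constants in this section may depend, and put $\lambda=\int g$. Let $\lvert A\rvert=N$, with $N$ so large that $g$ is supported in $(-N/4,N/4)$. For $a\in A$ define
\begin{equation}\label{eq:fourier}
g_a(\alpha,x):=\sum_{m\in\mathbb{Z}}g(N(a\alpha-x+m))=\frac1N\sum_{l\in\mathbb{Z}}\hat g(l/N)\,e(la\alpha-lx).
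\end{equation}
Then $0\leqslant g_a\leqslant1$, $\int g_a\,dx=\lambda/N$, and $G(g,A,\alpha)=\int\prod_a(1-g_a)\,dx$.

Let $p$ be a prime attaining the minimum in the definition of $\delta=\delta(A)$. Let $h$ and $K$ be positive integers with
\begin{equation}\label{eq:hK}
2hK\delta\leqslant1 .
\end{equation}
As $\delta\geqslant1/N$, we have $K\leqslant N/2$. List $A$ in non-decreasing order of $v_p$, and cut the list into consecutive blocks $B_1,\dots,B_K$ with $N/2K\leqslant\lvert B_i\rvert\leqslant2N/K$. Then
\begin{equation}\label{eq:sep}
v_p(b)\geqslant v_p(a)+h\qquad(a\in B_i,\ b\in B_{i+2}),
\end{equation}
because $\{a\}\cup B_{i+1}$ has more than $h\delta N$ elements, all with valuations in $[v_p(a),v_p(b)]$. Put
\[W_i:=\sum_{a\in B_i}g_a,\qquad\mu_i:=\int W_i\,dx=\frac{\lambda\lvert B_i\rvert}{N}\ll\frac1K .\]

Let $q_i$ be the largest power of $p$ dividing every element of $B_i$. Let $\mathcal{F}_i$ be the $\sigma$-algebra of Borel sets of $\alpha$ which are invariant under translation by $1/q_i$. For $i>K$ we take $B_i$ to be empty and $\mathcal{F}_i$ to be trivial. Then $\mathcal{F}_1\supset\mathcal{F}_2\supset\cdots$, and $g_a(\cdot,x)$ is $\mathcal{F}_i$-measurable whenever $a\in B_j$ with $j\geqslant i$.

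\begin{Lemma}\label{lem:mart}
For $1\leqslant i\leqslant K$ let $\Phi_i(\alpha,x)$ be a continuous function with values in $[0,1]$, which is $\mathcal{F}_{i+2}$-measurable for each $x$. Put
\[Y(\alpha):=\sum_{i=1}^K\int(W_i-\mu_i)\Phi_i\,dx .\]
Then $\int\lvert Y\rvert\,d\alpha\ll K^{-1/2}+(K2^{-h})^{1/2}$, and for every $t>0$
\[\meas\{\alpha:\lvert Y(\alpha)\rvert>t\}\ll\exp(-ct^2K)+t^{-2}K2^{-h}.\]
\end{Lemma}
\begin{proof}
Let $\overline{W}_i(\cdot,x)$ be the conditional expectation of $W_i(\cdot,x)$ given $\mathcal{F}_{i+2}$, and write $Y=\sum_iX_i+Y'$, where
\[X_i:=\int(W_i-\overline{W}_i)\Phi_i\,dx,\qquad Y':=\sum_i\int(\overline{W}_i-\mu_i)\Phi_i\,dx .\]
Both $W_i$ and $\overline{W}_i$ are non-negative with $x$-integral $\mu_i$, so $\lvert X_i\rvert\leqslant\mu_i$ for every $\alpha$. Also $X_i$ is $\mathcal{F}_i$-measurable and $\E(X_i\mid\mathcal{F}_{i+2})=0$. Hence the $X_i$ with $i$ of a given parity, read in decreasing order of $i$, are martingale differences. Since $\sum\mu_i^2\ll1/K$, the Azuma--Hoeffding inequality gives
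\[\meas\Big\{\alpha:\Big\lvert\sum_iX_i\Big\rvert>t/2\Big\}\leqslant4\exp(-ct^2K).\]

It is now enough to show that $\int\lvert Y'\rvert^2\,d\alpha\ll K2^{-h}$. If $i+2>K$ then $\overline{W}_i=\mu_i$. Otherwise, conditioning retains exactly the terms of (\ref{eq:fourier}) with $q_{i+2}\mid la$, and by (\ref{eq:sep}) these have $p^h\mid l$. The characters $e(la\alpha-lx)$ with $l\neq0$ are distinct for distinct pairs $(l,a)$. By Parseval's identity and the bound $\lvert\hat g(y)\rvert^2\ll(1+y^2)^{-1}$,
\[\iint\lvert\overline{W}_i-\mu_i\rvert^2\,d\alpha\,dx\leqslant\frac{\lvert B_i\rvert}{N^2}\sum_{l\neq0}\lvert\hat g(p^hl/N)\rvert^2\ll\frac{\lvert B_i\rvert}{Np^h}\ll\frac{1}{K2^h}.\]
The triangle inequality in $L^2$ gives the required bound.
\end{proof}

The next lemma reduces everything to a sum of this form and to the pairs that lie in the same or in adjacent blocks. Those pairs are measured by
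\[Z(\alpha):=\sum_{\lvert i-j\rvert\leqslant1}\ \sum_{\substack{a\in B_i,\ b\in B_j\\ a\neq b}}\int g_ag_b\,dx .\]

\begin{Lemma}\label{lem:tel}
There is a choice of the functions $\Phi_i$ in Lemma \ref{lem:mart} such that, for every $\alpha$,
\[G(g,A,\alpha)=e^{-\lambda}-Y(\alpha)+O\big(Z(\alpha)+1/K\big).\]
\end{Lemma}
\begin{proof}
Let $P_i:=\prod_{j\geqslant i}\prod_{a\in B_j}(1-g_a)$ and $G_i:=\int P_i\,dx$, so that $G_1=G(g,A,\alpha)$ and $G_i=1$ for $i>K$. We have $P_{i+1}-P_i=U_iP_{i+1}$, where $U_i:=1-\prod_{a\in B_i}(1-g_a)$ satisfies
\[W_i-\sum_{\substack{a,b\in B_i\\a\neq b}}g_ag_b\leqslant U_i\leqslant W_i .\]
In particular $0\leqslant P_{i+2}-P_{i+1}\leqslant W_{i+1}$, and therefore
\[0\leqslant W_iP_{i+2}-(P_{i+1}-P_i)\leqslant W_iW_{i+1}+\sum_{\substack{a,b\in B_i\\a\neq b}}g_ag_b .\]
Integrating over $x$ gives
\[G_{i+1}-G_i=\mu_iG_{i+2}+\int(W_i-\mu_i)P_{i+2}\,dx-Z_i,\]
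where $Z_i\geqslant0$ and $\sum_iZ_i\leqslant Z$. Since $G_{i+2}=G_{i+1}+O(1/K)$ and $1-\mu_i=e^{-\mu_i}+O(K^{-2})$, this becomes
\[G_i=e^{-\mu_i}G_{i+1}-\int(W_i-\mu_i)P_{i+2}\,dx+Z_i+O(K^{-2}).\]
Multiply by $w_i:=\exp(-\sum_{j<i}\mu_j)$ and sum over $i\leqslant K$. The terms $w_iG_i$ telescope, and we obtain the lemma with $\Phi_i=w_iP_{i+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $\delta$ is small in terms of $g$, and hence that $N\geqslant1/\delta$ is large. Take $h=\lceil3\log(1/\delta)\rceil$ and $K=\lfloor1/(2h\delta)\rfloor$, so that $K2^{-h}\leqslant\delta$. For $a\neq b$ the pair $(a\alpha-x,b\alpha-x)$ is uniformly distributed on the two-dimensional torus, so $\iint g_ag_b\,d\alpha\,dx=\lambda^2/N^2$. Thus $\int Z\,d\alpha\ll1/K$, and the theorem follows from Lemmas \ref{lem:mart} and \ref{lem:tel}.
\end{proof}

For almost everywhere convergence this first moment bound on $Z$ is too weak. We show instead that pairs in distant blocks use up the whole of the pair correlation.

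\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat one test function $g$. For large $N$ we apply the construction above to $A_N$, with
\[h=\lceil5\log\log N\rceil,\qquad K=\min\big(\lfloor1/(2h\delta(A_N))\rfloor,\lfloor\log N\rfloor\big).\]
Then (\ref{eq:hK}) holds, $K/\log\log N\to\infty$, and $K2^{-h}\leqslant(\log N)^{-2}$. For fixed $t$, the measure in Lemma \ref{lem:mart} is therefore $O_t((\log N)^{-2})$.

Fix $\eta\in(0,1)$, and for now let $N$ run through the values $N_j=\lfloor e^{\eta j}\rfloor$. If admissible functions $\Phi_i$ are chosen for each such $N$, the Borel--Cantelli lemma shows that $Y(\alpha)\to0$ for almost all $\alpha$. We use this for the choice made in Lemma \ref{lem:tel} and, for each $M\in\mathbb{N}$, for
\[\Phi_i=\frac{\min(S_{i+2},M)}{M},\qquad\text{where } S_i:=W_i+W_{i+1}+\dots+W_K .\]
Fix an $\alpha$ at which all these countably many limits hold and the pair correlations are poissonian.

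Let $\phi(y)=\int g(u)g(u+y)\,du$, which is even, continuous, and compactly supported. The pair correlation hypothesis gives
\begin{equation}\label{eq:ppc}
\sum_{a\neq b}\int g_ag_b\,dx=\frac1N\sum_{a\neq b}\phi\big(N\Vert\alpha(a-b)\Vert\big)\longrightarrow\int\phi=\lambda^2 .
\end{equation}
In particular $\int S_i^2\,dx\leqslant\int S_1^2\,dx\leqslant\lambda+\lambda^2+o(1)$ for all $i$. The left-hand side of (\ref{eq:ppc}) equals $Z+2\sum_i\int W_iS_{i+2}\,dx$. For fixed $M$, using $\min(S,M)\geqslant S-S^2/M$, we have
\begin{align*}
2\sum_i\int W_iS_{i+2}\,dx&\geqslant2\sum_i\int W_i\min(S_{i+2},M)\,dx\\
&=2\sum_i\mu_i\int\min(S_{i+2},M)\,dx+o(1)\\
&\geqslant2\sum_{i}\sum_{i'\geqslant i+2}\mu_i\mu_{i'}-O(1/M)-o(1).
\end{align*}
The main term is $\lambda^2+O(1/K)$. As $M$ is arbitrary, comparison with (\ref{eq:ppc}) shows that $Z(\alpha)\to0$. Lemma \ref{lem:tel} now gives $G(g,A_{N_j},\alpha)\to e^{-\lambda}$.

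We fill in the remaining values of $N$ much as in \cite{BW}. If $N_j\leqslant N\leqslant N_{j+1}$ and $j$ is large, then comparing the two products factor by factor gives
\[\lvert G(g,A_N,\alpha)-G(g,A_{N_j},\alpha)\rvert\leqslant N_j\int_{\mathbb{R}}\lvert g(Ny)-g(N_jy)\rvert\,dy+\frac{\lambda(N-N_j)}{N}\ll\eta .\]
Letting $\eta$ tend to $0$ through a sequence completes the proof.
\end{proof}

\section{Powered numbers}\label{sec:powered}
We now prove Theorem \ref{thm:powered}. A typical powered number has far fewer distinct prime factors than it has prime factors in all. Powers of its primes can therefore be traded for powers of $p_1,\dots,p_r$ in many ways, at almost no cost to the radical. We use the following theorem of de Bruijn.

\begin{Theorem}[\cite{dB}]\label{thm:dB}
Let $D(y):=\sum_{t\leqslant y}1/\rad(t)$. Then $\log D(y)\sim(8\log y/\log\log y)^{1/2}$ as $y\to\infty$.
\end{Theorem}

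Constants in this section may depend on $k$ and $p_1,\dots,p_r$, and we may take $x$ to be large. Put $L=\log x$, $T=x^{1-1/k}$, and $V=\log D(T)$. By Theorem \ref{thm:dB} we have $V=L^{1/2+o(1)}$ and $D(x)=e^{O(V)}$.

Each $m$ can be written uniquely as $\rho t$ with $\rho$ squarefree and $\rad(t)\mid\rho$, namely with $\rho=\rad(m)$. The conditions $m\in\mathcal{M}_k$ and $m\leqslant x$ together say that
\[\rho\leqslant R(t):=\min\big(t^{1/(k-1)},x/t\big)=x^{1/k}\min\big((t/T)^{1/(k-1)},T/t\big).\]
Let $n(t)$ be the number of such $\rho$. Then $M(x)=\sum_{t\leqslant x}n(t)$ and $n(t)\leqslant R(t)/\rad(t)$. The number of squarefree integers up to $y$ that are coprime to $t$ is
\[\frac{6y}{\pi^2}\prod_{p\mid t}\frac{p}{p+1}+O(2^{\omega(t)}y^{1/2}),\]
and so
\begin{equation}\label{eq:nt}
n(t)\asymp R(t)\prod_{p\mid t}\frac1{p+1}\qquad\text{if } t\leqslant x\text{ and }\frac{R(t)}{\rad(t)}\geqslant x^{1/2k}.
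\end{equation}

Let $\eta=\frac14\min(1/k,1-1/k)$, $z=\exp(L^{1/20})$, and $p_0=\max_sp_s$. Write $t=t_1t_2$, where $t_1$ is the largest divisor of $t$ composed of primes in $(p_0,z]$. Call $t\leqslant x$ \emph{typical} if
\[\lvert\log(t/T)\rvert\leqslant L^{2/3},\qquad\omega(t)\leqslant L^{2/3},\qquad t_2\leqslant x^{\eta}.\]
A typical $t$ satisfies
\begin{equation}\label{eq:typ}
R(t)=x^{1/k+o(1)},\qquad\rad(t)\leqslant z^{\omega(t)}t_2\leqslant x^{\eta+o(1)},\qquad\Omega(t_1)\geqslant\frac{\log t_1}{\log z}\gg L^{19/20}.
\end{equation}
In particular (\ref{eq:nt}) applies to it, with room to spare.

\begin{Lemma}\label{lem:typ}
The sum of $n(t)$ over those $t\leqslant x$ that are not typical is $O(e^{-cV}M(x))$.
\end{Lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:atyp}
\sum_{\substack{t\leqslant x\\ t\text{ not typical}}}\frac{R(t)}{\rad(t)}\ll x^{1/k}e^{(1-c)V}.
\end{equation}
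Those $t$ that fail the first condition contribute at most $x^{1/k}\exp(-cL^{2/3})D(x)=o(x^{1/k})$. Since $2^{\omega(t)}$ counts the factorisations of $t$ into two coprime factors, those that fail the second contribute at most $x^{1/k}2^{-L^{2/3}}D(x)^2=o(x^{1/k})$.

If $t$ satisfies the first condition but not the third, then $t_1\leqslant Tx^{-\eta/2}$. By Theorem \ref{thm:dB}, the sum of $1/\rad(t_1)$ over this range is at most $e^{(1-c)V}$. To sum over $t_2$ we use Rankin's trick with $\sigma=L^{-21/40}$. Since $p^\sigma-1\geqslant\sigma\log p$ and $\sum_{p>z}1/(p\log p)\ll1/\log z$,
\[\sum_{t_2\leqslant x}\frac1{\rad(t_2)}\leqslant x^{\sigma}\prod_{p\leqslant p_0\text{ or }p>z}\Big(1+\frac1{p(p^\sigma-1)}\Big)\leqslant\exp\big(O(L^{19/40})\big)=e^{o(V)}.\]
This proves (\ref{eq:atyp}).

Every $t\leqslant T$ can be moved into $(T/2,T]$ by multiplying it by a power of $2$. This map is $O(L)$-to-one and at most doubles the radical, so
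\[\sum_{T/2<t\leqslant T}\frac{R(t)}{\rad(t)}\gg\frac{x^{1/k}e^V}{L}.\]
By (\ref{eq:atyp}), the same holds when the sum is restricted to typical $t$. Since $\prod_{p\mid t}(1+1/p)\ll L$, we deduce from (\ref{eq:nt}) that $M(x)\gg x^{1/k}e^VL^{-2}$. Together with (\ref{eq:atyp}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:powered}]
If $v_{p_s}(m)=j_s$ then $v_{p_s}(t)=\max(j_s-1,0)$. Let $\mathcal{T}$ be the set of typical $t$ with these valuations. By Lemma \ref{lem:typ} it suffices to bound $\sum_{t\in\mathcal{T}}n(t)$.

A \emph{move} from $t\in\mathcal{T}$ consists of a prime $q\mid t_1$ and integers $i_1,\dots,i_r\geqslant0$ with $\sum_si_s<v_q(t)$. Its result is the integer
\[t':=t\prod_{s=1}^rq^{-i_s}p_s^{\lfloor i_s\log q/\log p_s\rfloor}.\]
We have $t/(p_1\cdots p_r)\leqslant t'\leqslant t$, so $R(t')\asymp R(t)$. The prime factors of $t'$ are those of $t$, possibly together with some of the $p_s$. Hence (\ref{eq:nt}) and (\ref{eq:typ}) give $n(t')\asymp n(t)$.

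By H\"older's inequality and (\ref{eq:typ}), the number of moves from a given $t$ is
\[\gg\sum_{q\mid t_1}v_q(t)^r\geqslant\frac{\Omega(t_1)^r}{\omega(t_1)^{r-1}}\gg L^{2/3+17r/60}.\]
On the other hand, $t'$ and $q$ determine both the move and $t$. Indeed, $v_{p_s}(t)$ is prescribed, so $t'$ determines $\lfloor i_s\log q/\log p_s\rfloor$, and this determines $i_s$ because $q>p_s$. As $q$ is one of the at most $L^{2/3}$ prime factors of $t'$ exceeding $p_0$, each $t'$ results from at most $L^{2/3}$ moves. Summing $n(t)\asymp n(t')$ over all moves, we obtain
\[L^{2/3+17r/60}\sum_{t\in\mathcal{T}}n(t)\ll L^{2/3}\sum_{t'\leqslant x}n(t')=L^{2/3}M(x).\]
Since $17/60>1/4$, the theorem follows.
\end{proof}

\section{Sum-product estimates}\label{sec:sp}
It remains to prove Theorem \ref{thm:sp}. We examine the valuations one prime at a time, in the manner of P\'alv\"olgyi and Zhelezov \cite{PZ}, using the entropy form of that method due to Green, Manners, and Tao \cite{GMT}.

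Let $H$ denote Shannon entropy. For finitely supported probability measures $\mu,\nu$ on an abelian group, the Ruzsa distance is
\[d(\mu,\nu):=H(X-Y)-\tfrac12H(\mu)-\tfrac12H(\nu),\]
where $X$ and $Y$ are independent with laws $\mu$ and $\nu$. It is symmetric, satisfies the triangle inequality, and is at least $\frac12\lvert H(\mu)-H(\nu)\rvert$ (see \cite{GMT}).

\begin{Lemma}\label{lem:atom}
If $\mu$ is a finitely supported probability measure on $\mathbb{Z}$ whose largest atom has mass $b$, then $H(\mu)\ll d(\mu,\mu)/b$.
\end{Lemma}
\begin{proof}
We may assume that $b<1$. Let $X,Y$ be independent with law $\mu$, and let $\mu(j)=b$. Write $H_2$ for the binary entropy function and $H^*$ for the entropy of $X$ conditioned on $X\neq j$, so that $H(\mu)=H_2(b)+(1-b)H^*$.

Suppose first that $b\geqslant b_0$, where $b_0<1$ is an absolute constant close to $1$. The probability that $X\neq Y$ lies between $2b(1-b)$ and $1/2$. Reveal whether $X=Y$, and then condition on which of $X,Y$ equal $j$. This gives
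\[H(X-Y)\geqslant H_2(2b(1-b))+2b(1-b)H^*\geqslant\tfrac32H(\mu),\]
because $H_2(2b(1-b))/H_2(b)\to2$ as $b\to1$. Hence $H(\mu)\leqslant2d(\mu,\mu)$.

Suppose instead that $b<b_0$. The distance $d(\mu,\mu)$ is the mutual information between $Y$ and $X-Y$, and $\sgn(X-Y)$ has mean zero. By Pinsker's inequality,
\[d(\mu,\mu)\geqslant\tfrac12\E\big(\E(\sgn(X-Y)\mid Y)^2\big)=\tfrac16\Big(1-\sum_n\mu(n)^3\Big)\geqslant\tfrac16(1-b_0^2).\]
Conditioning on whether $X=j$ also gives
\[H(X-Y)\geqslant bH(\mu)+(1-b)H^*\geqslant(1+b)H(\mu)-\log2 .\]
Therefore $bH(\mu)\leqslant d(\mu,\mu)+\log2\ll d(\mu,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sp}]
Let $X=(X_1,\dots,X_n)$ be the vector of valuations of a uniformly random element of $A$, at the primes that divide some element of $A$. Let $X'$ be an independent copy. The hypothesis gives $H(X+X')\leqslant(1+\varepsilon)H(X)$. By the triangle inequality, passing through the law of $-X$, we have $H(X-X')\leqslant(1+2\varepsilon)H(X)$.

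Let $\mu_i$ be the conditional law of $X_i$ given $X_1,\dots,X_{i-1}$, and define $\mu_i'$ from $X'$ in the same way. These are independent, identically distributed random measures. By the chain rule, and because conditioning does not increase entropy,
\[\sum_i\E d(\mu_i,\mu_i')\leqslant H(X-X')-H(X)\leqslant2\varepsilon\sum_i\E H(\mu_i).\]
Since $H(X)>0$, we can fix an $i$ with $\E H(\mu_i)>0$ and $\E d(\mu_i,\mu_i')\leqslant2\varepsilon\E H(\mu_i)$.

Write $\delta=\delta(A)$. The variable $X_i$ takes some value with probability at least $\delta$. Hence, with probability at least $\delta/2$, the measure $\mu_i$ has an atom of mass at least $\delta/2$. On this event Lemma \ref{lem:atom} and the inequality $d(\mu_i,\mu_i)\leqslant2d(\mu_i,\mu_i')$ give
\[H(\mu_i')\leqslant H(\mu_i)+2d(\mu_i,\mu_i')\ll\delta^{-1}d(\mu_i,\mu_i').\]
The event is independent of $\mu_i'$, so taking expectations yields
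\[\delta^2\E H(\mu_i)\ll\E d(\mu_i,\mu_i')\leqslant2\varepsilon\E H(\mu_i).\]
Thus $\delta\ll\varepsilon^{1/2}$.
\end{proof}

\section{Final remarks}
Our results concern convergence in distribution, which is what governs the gaps. We have not shown that the correlation functions of order three or more converge. That would need control of rare large clusters, which the proof is designed to avoid.

In Theorem \ref{thm:main}, one factor of $\log\log N$ separates the blocks and the other makes the Azuma--Hoeffding bound summable. We do not know whether $\delta(A_N)\to0$ would be enough.

The real limitation is the need for $\delta(A_N)$ to be small at all. For the $k$th powers $\delta(A_N)\to1/2$, and every translation of $\alpha$ by a non-integral rational moves a positive proportion of the points, so the first step of section 2 is unavailable. It seems natural to ask whether $E(A_N)=o(N^3)$ alone forces the Poisson law in measure. A positive answer would cover the $k$th powers and all their subsets, but it would require a new idea.

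\end{document}
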